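\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.8cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ee}{\mathbf e}
\newcommand{\oo}{\mathbf o}
\newcommand{\sa}{\mathsf a}
\renewcommand{\sb}{\mathsf b}
\newcommand{\cI}{\mathcal I}
\newcommand{\ve}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\g}{\gamma}

\title{Absence of deep wells for the hard-core model\\ on square grid graphs at fixed activity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Glauber dynamics for the hard-core model on the $L\times L$ toric grid at a fixed activity. We show that, whenever two phases coexist, the tunneling between them is the only slow motion of the system. One nonzero eigenvalue of the generator is exponentially small in $L$, and all the others are at least polynomial in $1/L$. From every initial configuration the dynamics reaches a mixture of the even and odd phases in polynomial time, and from the empty configuration it reaches equilibrium in polynomial time. With even boundary conditions it mixes in polynomial time on every finite domain. The proof also covers the Ising antiferromagnet in a field. It uses no expansion, exact solution or Ornstein--Zernike theory.
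\end{abstract}

\section{Introduction}
We consider the \emph{hard-core lattice gas} on a square grid graph with periodic boundary conditions. Its configurations are the independent sets of the graph, and each particle carries a weight $\lambda=e^\beta$, called the \emph{activity}. Particles appear and disappear one at a time according to Glauber dynamics.

When the side length $L$ is fixed and $\beta\to\infty$, the dynamics is well understood. Nardi, Zocca and Borst \cite{NZB} showed that the two chessboard configurations $\ee$ and $\oo$ are the only stable states, that the barrier between them is $L+1$, and that there are \emph{no deep wells}: every other configuration reaches $\{\ee,\oo\}$ across a smaller barrier. Baldassarri, Jacquier and Zocca \cite{BJZ} then studied the geometry of the critical configurations. The absence of deep wells is the property that reduces the dynamics to a process with two states, both in the pathwise approach \cite{OV} and in the potential-theoretic one \cite{BdH}.

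A phase transition, however, concerns fixed $\lambda$ and large $L$, and much less is known in this regime. The even and odd phases coexist for large $\lambda$ \cite{Dob}, in particular for $\lambda>5.3506$ \cite{BCGRT}, and conjecturally for all $\lambda$ above approximately $3.796$ \cite{BET}. There are never more than two extremal phases \cite{GH}. For large $\lambda$ the mixing time on the torus is exponentially large \cite{Borgs,Ran,BGRT}. These results exhibit one bottleneck, but they do not exclude others. Droplets, stripes and networks of interfaces could all trap the dynamics, and their lifetime cannot be read from the energy, since entropy contributes at the same order.

In this paper we prove that there are no other bottlenecks, at every activity with phase coexistence. After a polynomial time, the law of the process is described by a single number, the weight of the even phase, and this number relaxes at a single exponential rate. In particular, the dynamics started from the empty configuration samples the Gibbs measure in polynomial time. A different sampling algorithm, for sufficiently large $\lambda$, was given in \cite{HPR}.

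The closest earlier work concerns the ferromagnetic Ising model in a square with plus boundary conditions. After the bounds of \cite{Mar,MT,LMST}, polynomial mixing was proved recently by Ganguly and Gheissari \cite{GG}, using the Ornstein--Zernike description of the interface. Relaxation on the torus from ground states and from strongly biased initial states is treated in \cite{GSi,GSl}. For the hard-core model the symmetry between the phases is a lattice translation, and we have neither a random-cluster representation nor an Ornstein--Zernike theory at our disposal. On the torus there is also no boundary to drive the interfaces.

Our main new tool is a way to translate an interface rigidly, one piece at a time, at polynomial cost. It only requires that the interface has no near contacts with itself or with other interfaces. A near contact can be turned into a large droplet by a local modification, so it is enough to exclude droplets. We do this first in equilibrium, and then for all laws that the dynamics can reach at late times.

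Several ingredients are borrowed. The crossing estimates adapt the arguments of Duminil-Copin and Tassion \cite{DCT}; see also \cite{DGPS}. Using monotonicity to replace a worst-case initial state by a typical one is an idea of \cite{GG}. The study of laws with small entropy production goes back to Holley \cite{Hol}, and a quantitative version is in \cite{LMRRW}. We also use disagreement couplings \cite{vdBM} and the expression of free energies through conditional marginals \cite{GK}.

The paper is organized as follows. Section~\ref{sec:model} describes the model and states the results. Section~\ref{sec:aux} collects definitions and auxiliary results, from which the main theorems are derived in Section~\ref{sec:main}. The auxiliary results are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:future} lists what remains open.

\section{Model description and main results}\label{sec:model}
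Let $L$ be even and $\Lambda=(\Z/L\Z)^2$. The Gibbs measure $\mu$ gives to an independent set of $\Lambda$ with $N$ particles a probability proportional to $\lambda^N$. Each site is resampled at rate one from its conditional law under $\mu$. For $\lambda\geq1$ this is the continuous-time version of the chain in \cite{BJZ}, up to a constant time change. We write $P_t$ for the semigroup, $0<\kappa_1\leq\kappa_2\leq\cdots$ for the nonzero eigenvalues of minus the generator, and $\|\cdot\|$ for the total variation norm.

We color an even site \emph{plus} if it is occupied and an odd site \emph{plus} if it is empty. All other sites are \emph{minus}. Thus $\ee$ is all plus and $\oo$ is all minus. The measure $\mu$ is proportional to the product over edges of the weights
\begin{equation}\label{eq:weights}
\begin{cases}
1&\text{if the endpoints have the same color},\\
\sa&\text{if the even endpoint is minus and the odd one is plus},\\
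\sb&\text{if the even endpoint is plus and the odd one is minus},
\end{cases}
\end{equation}
with $\sa=\lambda^{-1/4}$ and $\sb=0$. All our proofs apply to any $\sa>0$ and $\sb\geq0$ with $\sa\sb\leq1$. The choice $\sa=e^{-2\beta-h/2}$, $\sb=e^{-2\beta+h/2}$ is the Ising antiferromagnet in a field $h$, and for $h=0$ it is equivalent to the ferromagnet. A coloring is \emph{admissible} if it has positive weight. The \emph{empty} configuration is the one with all even sites minus and all odd sites plus.

Let $\mu_\infty^+$ and $\mu^-_\infty$ be the infinite-volume limits with plus and minus boundary conditions. There is \emph{phase coexistence} if $\mu_\infty^+\neq\mu_\infty^-$, and we assume this from now on. Let $M$ be the number of plus sites minus the number of minus sites. The two phases on the torus are
\[
\mu^\ee:=\mu(\,\cdot\mid M>0),\qquad \mu^\oo:=\mu(\,\cdot\mid M<0).
\]

\begin{thm}[No deep wells]\label{thm:main}
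Assume phase coexistence. There is $c>0$, and for every $k$ there is $C$, such that the following statements hold for all large even $L$.
\begin{itemize}
\item[(i)] $\kappa_1\leq e^{-cL}$ and $\kappa_2\geq L^{-C}$.
\item[(ii)] The eigenfunction $f$ of $\kappa_1$ can be normalized so that $\max|f|=1$, $f(\ee)\geq1-L^{-k}$, and, for every configuration $\s$ and every $t\geq L^C$,
\[
\Bigl\|P_t(\s,\cdot)-\frac{1+e^{-\kappa_1t}f(\s)}2\,\mu^\ee-\frac{1-e^{-\kappa_1t}f(\s)}2\,\mu^\oo\Bigr\|\leq L^{-k}.
\]
\item[(iii)] If $\s$ is the empty configuration, then $\|P_t(\s,\cdot)-\mu\|\leq L^{-k}$ for all $t\geq L^C$.
\end{itemize}
\end{thm}

By (ii) and the Markov property, the process $\operatorname{sign}M$ started from $\ee$ and observed on the time scale $2/\kappa_1$ converges, in finite-dimensional distributions, to the two-state chain with unit rates. Likewise, the worst-case mixing time is $(\log2+o(1))/\kappa_1$. The proof also treats domains with a boundary.

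\begin{thm}[Even boundary conditions]\label{thm:even}
Assume phase coexistence. There is $C$ such that, on every finite $D\subset\Z^2$ with plus boundary conditions, the mixing time is at most $(2+\operatorname{diam}D)^C$.
\end{thm}

For the ferromagnetic Ising model on squares, Theorem~\ref{thm:even} is the main result of \cite{GG}.

\section{Definitions and auxiliary results}\label{sec:aux}
Distances are taken in the sup norm, $L$ is large, and we ignore harmless roundings. The constants $c,C>0$ may change from line to line. We often use scales $\rho=A\log L$ with $A$ large, and we write
\[
\ve(\rho)\quad\text{for any quantity bounded by}\quad L^Ce^{-c\rho},\quad\text{with $c$ and $C$ independent of $A$}.
\]

\subsection{Clusters and contours}
Add a vertex at the center of each face and join it to the four corners. The centers receive independent fair colors, refreshed at rate one. They do not interact with the sites, but they turn the lattice into a triangulation. All paths and clusters refer to this triangulation, while a \emph{row} or \emph{column} consists of sites.

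A \emph{contour} is a closed curve of the dual graph that separates the two colors. Distinct contours are disjoint. A cluster or contour is \emph{contractible} if its lifts to the plane are finite, and diameters are measured on lifts. A \emph{loop} is a noncontractible closed path.

A \emph{system} consists of a set of \emph{free} vertices and an arbitrary coloring of the remaining, \emph{frozen}, vertices. Only edges with a free endpoint carry weights. We keep the letter $\mu$ for the equilibrium of the system under discussion. A \emph{plus domain} is a system whose frozen vertices are all plus; the whole torus is allowed. We use four standard facts, see \cite{GHM}.
\begin{itemize}
\item[(F1)] The equilibrium satisfies the FKG inequality and increases with the frozen colors. The dynamics is monotone. The \emph{bottom chain}, started from all minus, is stochastically increasing in time. Its law at each time is positively associated \cite{Har}.
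\item[(F2)] Lattice isometries that preserve parity are symmetries. Those that reverse parity are symmetries when combined with the exchange of the two colors. Hence every statement below has a version with the colors exchanged.
\item[(F3)] To \emph{explore} a set is to reveal it, the minus clusters that meet it, and their neighbors. Each revealed vertex adjacent to an unrevealed one is plus. Changing unrevealed vertices does not change the outcome of the exploration.
\item[(F4)] A set $S$ of free vertices can be given one color by modifying only $S$ and its neighbors. This changes the weight by a factor at most $e^{C|S|}$.
\end{itemize}
A \emph{Dobrushin band} is a cylinder of free rows, with a frozen plus row below and a frozen minus row above, called its \emph{walls}. The first two results are proved in Section~\ref{sec:cross}.

\begin{lem}[Pushing]\label{lem:push}
For every $\delta>0$ there is $c>0$ with the following property. In a Dobrushin band with $n$ rows, $n$ large, and even circumference $m\geq10n$, with probability at least $c^{m/n}$ no minus path joins the minus wall to the row $(1-\delta)n$.
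\end{lem}

\begin{prop}[Exponential decay]\label{prop:decay}
In every finite plus domain of the plane, a given vertex belongs to a minus cluster of diameter at least $r$ with probability at most $Ce^{-cr}$.
\end{prop}

\begin{cor}[Two bounds on the torus]\label{cor:torus}
There is $\delta_0\in(0,1/10)$ such that, for $r\leq L$, the following hold.
\begin{itemize}
\item[(i)] Let $B$ be a box of side at most $L/2$ whose frozen vertices are all plus. Given the colors outside $B$, the probability that a minus cluster of diameter at least $r$ lies in the interior of $B$ is $\ve(r)$.
\item[(ii)] Call a plus domain \emph{thin} if it lies within $\delta_0L$ consecutive rows. In a thin plus domain, the probability that there is a minus cluster of diameter at least $r$ is $\ve(r)$.
\end{itemize}
\end{cor}
\begin{proof}
For (i), explore the boundary of $B$ and apply Proposition~\ref{prop:decay}. For (ii), clusters of horizontal extent less than $L/4$ are covered by (i). Any other cluster crosses $L/4$ consecutive columns. By (F4) we can make a distant column plus at cost $e^{C\delta_0L}$, after which the domain is planar. So such a crossing has probability at most $L^Ce^{C\delta_0L-cL}$.
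\end{proof}

\subsection{Balanced laws}
Let $c(\s,\s^x)$ be the rate at which the color of $x$ changes. The \emph{imbalance} of a law $\nu$ is
\[
\cI(\nu):=\sum_{\s,x}\bigl|\nu(\s)c(\s,\s^x)-\nu(\s^x)c(\s^x,\s)\bigr|.
\]
An estimate holds \emph{for balanced $\nu$} if, once its scales are fixed, there is $K$ such that it holds whenever $\cI(\nu)\leq L^{-K}$. The equilibrium has imbalance zero. We write $\Pi_B$ for the operation of resampling the free vertices of $B$ from their conditional equilibrium. The next two lemmas are proved in Section~\ref{sec:bal}.

\begin{lem}[Basic properties]\label{lem:bal}
In any system on the torus, for any law $\nu$:
\begin{itemize}
\item[(i)] For every $t>0$ there is $s\leq t$ with $\cI(\nu P_s)\leq CL^2t^{-1/2}$.
\item[(ii)] If $P'_t$ is obtained by suppressing some transitions together with their reversals, then $\|\nu P'_t-\nu\|\leq t\,\cI(\nu)$.
\item[(iii)] For every $A$ there is $K$ such that $\|\nu\Pi_B-\nu\|\leq L^K\cI(\nu)+e^{-L}$ for all boxes $B$ of side at most $A\log L$.
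\end{itemize}
\end{lem}

\begin{lem}[Small clusters force equilibrium]\label{lem:bulk}
Consider a plus domain, let $\rho=A\log L$, and let $G$ be the event that all minus clusters have diameter less than $\rho$. There are $K=K(A)$ and a law $\pi$ such that, for every $\nu$,
\[
\|\nu(\,\cdot\cap G)-\nu(G)\pi\|\leq\ve(\rho)+L^K\cI(\nu).
\]
The law $\pi$ is obtained from the all-plus coloring by three rounds of resampling. Each round resamples non-adjacent rectangles of side at most $40\rho$. In a thin plus domain, $\pi$ can be replaced by $\mu$.
\end{lem}

\subsection{Moving a contour}
Fix scales $\rho_i=A_i\log L$ with $A_0\ll A_1\ll A_2$. In this subsection the system is the torus or a Dobrushin band of circumference $L$. In the second case we extend the walls to an admissible frozen coloring of the rest of the torus, with one noncontractible contour far from the band.

A coloring is \emph{pinched} at a point $z$ if at least four contour arcs cross the annulus around $z$ with radii $\rho_0$ and $\rho_1$. Let $\mathsf{Drop}(\rho)$ be the event that some contractible cluster, of either color, has diameter at least $\rho$.

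\begin{lem}[A pinch yields a droplet]\label{lem:pinch}
For balanced $\nu$, and $z$ at distance at least $\sqrt L$ from the frozen vertices,
\[
\nu(\text{pinched at }z)\leq e^{C\rho_0}\bigl(\nu(\mathsf{Drop}(\rho_1/2))+\ve(\rho_1)\bigr).
\]
\end{lem}

For an admissible coloring $\eta$, the \emph{pins} of $\eta$ are the frozen vertices and the endpoints of the edges crossed by its contours. Let $[\eta]$ be the set of colorings $\s$ that agree with $\eta$ on the pins and for which all components of $\{\s\neq\eta\}$ have diameter less than $\rho_2$. If $\s\in[\eta]$, then every contour of $\eta$ is a contour of $\s$. Any other contour of $\s$ runs along a component of $\{\s\neq\eta\}$, so it is contractible.

Call $\eta$ \emph{striped} if it is admissible and has no contractible contour. The sets $[\eta]$ with $\eta$ striped are disjoint. They cover the complement of $\mathsf{Drop}(\rho_2)$, as one sees by erasing all contractible contours.

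Fix $v\in\{(2,0),(0,2)\}$. A pair $(\eta,\g)$ is \emph{movable} if $\eta$ is striped, $\g$ is a contour of $\eta$ at distance at least $\sqrt L$ from the frozen vertices, and $\eta$ is not pinched at any point of $\g$. The other contours are then at distance more than $\rho_0$ from $\g$. Let $\eta^\g$ be the striped coloring obtained by translating $\g$ by $v$ and keeping the other contours in place.

\begin{prop}[Translation of a contour]\label{prop:move}
For all $A_0<A_1$, if $A_2$ is large enough, then for balanced $\nu$
\[
\sum_{(\eta,\g)\text{ movable}}\bigl|\nu[\eta]-\nu[\eta^\g]\bigr|\leq\ve(\rho_0).
\]
\end{prop}

Lemma~\ref{lem:pinch} and Proposition~\ref{prop:move} are proved in Section~\ref{sec:move}.

\section{No deep wells: Proof of the main theorems}\label{sec:main}
Set $\ell:=\delta_0L/10$ and $r:=\ell/100$. We first show that a flat interface crosses a band in polynomial time. We use this to erase droplets, and we then exclude stripes.

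\subsection{An interface crosses a band}
\begin{lem}[Sweeping]\label{lem:sweep}
For every $\delta>0$ there are $c,A_*,K_*>0$ with the following property. Consider the bottom chain of a Dobrushin band of circumference $L$ with $n\in[\ell/20,\ell]$ rows. At any time $t\geq L^{K_*}$, with probability at least $c$, every minus path that meets the lowest $(1-\delta)n$ rows has diameter less than $A_*\log L$.
\end{lem}
\begin{proof}
Let $X$ be this chain, on the rows $1,\dots,n$. Let $\mathcal S$ be the Dobrushin band on the rows $-n+1,\dots,n$, with equilibrium $\mu$. Let $\mathcal F_y$ be the set of striped colorings that have exactly one contour in $\mathcal S$, located between the heights $y$ and $y+\delta n/2$, and that are not pinched on it. Put $\mathcal A_y:=\bigcup_{\eta\in\mathcal F_y}[\eta]$ and $y_0:=-n/2$.

\medskip\noindent{\bf Step 1: $\mu(\mathcal A_{y_0})\geq c$.}
Apply Lemma~\ref{lem:push} below the height $y_0+\delta n/4$, and then, with colors exchanged, above it. With probability at least $c$ there is a plus loop below a minus loop, both between the heights $y_0$ and $y_0+\delta n/2$. A noncontractible contour lies between them.

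Given the lowest noncontractible contour of $\mathcal S$, the region above it is a thin minus domain. Given the highest one, the region below it is a thin plus domain. By Corollary~\ref{cor:torus}(ii), with probability $1-o(1)$ these two contours coincide. The same corollary gives $\mu(\mathsf{Drop}(\rho))\leq\ve(\rho)$. By Lemma~\ref{lem:pinch}, for $A_1$ large, pinches away from the walls have probability $o(1)$. This proves the claim.

\medskip\noindent{\bf Step 2: a typical interface moves.}
Start the dynamics of $\mathcal S$ from $\nu_0:=\mu(\,\cdot\mid\mathcal A_{y_0})$. By Lemma~\ref{lem:bal}(i), its law $\nu_s$ is balanced at some polynomial time $s$. Reversibility and the Cauchy--Schwarz inequality give
\[
\nu_s(\mathcal A_{y_0})=\frac{\mu\bigl((P_{s/2}\mathbf 1_{\mathcal A_{y_0}})^2\bigr)}{\mu(\mathcal A_{y_0})}\geq\mu(\mathcal A_{y_0})\geq c.
\]
Apply Proposition~\ref{prop:move} at most $L$ times with $v=(0,2)$ and $A_0$ large. We obtain $\nu_s(\mathcal A_{y_1})\geq c/2$ for $y_1=(1-3\delta/4)n$. On $\mathcal A_{y_1}$ the increasing event in the statement holds, with $A_*=A_2$.

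\medskip\noindent{\bf Step 3: comparison.}
Let $Y$ be the bottom chain on the rows of $\mathcal S$ with \emph{both} walls minus, and let $\mu^-$ be its equilibrium. Since $Y_t$ is stochastically below $\mu^-$, its plus clusters have logarithmic diameter with probability $1-o(1)$. By Lemmas~\ref{lem:bal}(i) and~\ref{lem:bulk}, the law of $Y_{s_0}$ is within $o(1)$ of $\mu^-$ at some polynomial time $s_0$.

Under $\nu_0$, given the contour, the law above it is within $o(1)$ of the equilibrium of a smaller minus domain. That equilibrium is stochastically below $\mu^-$. Now $X\geq Y$, and $X$ is plus on the rows $\leq0$. Hence $X_{s_0}$ dominates a sample of $\nu_0$ with probability $1-o(1)$. From then on $X$ dominates the dynamics of $\mathcal S$. So the event has probability at least $c/3$ at time $s_0+s$, and at all later times by (F1).
\end{proof}

\subsection{Plus boundary conditions}
Let $W$ be a square of side $\ell$. For a small constant $\delta_1$, let $Q_j$ be the concentric square of side $j\delta_1\ell$.

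\begin{lem}[Erosion]\label{lem:erode}
If $\delta_1$ is small enough, then for every large $A$ there is $K$ such that the following hold, with $\rho=A\log L$, for any initial coloring and any time $t\geq L^K$.
\begin{itemize}
\item[(i)] In a plus domain contained in $W$, a minus path of diameter at least $\rho$ exists with probability $\ve(\rho)$.
\item[(ii)] In a system contained in $W$ whose frozen minus vertices all lie in $Q_1$, a minus path of diameter at least $r$ exists with probability $\ve(\rho)$.
\end{itemize}
\end{lem}
\begin{proof}
We start with (ii). By monotonicity it suffices to treat the bottom chain $X$ on $W\setminus Q_1$, with $Q_1$ frozen minus. It dominates the bottom chain of the Dobrushin band whose plus wall is just below $W$ and whose minus wall contains the bottom side of $Q_1$. The same holds in the three other directions. By Lemma~\ref{lem:sweep} and positive association, at any time after $L^{K_*}$ the following event has probability at least $c$: every minus path that meets $W\setminus Q_2$ has diameter less than $\rho$.

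Choose a polynomial time $T\geq L^{K_*}$ at which the law of $X_T$ is balanced, and explore $Q_2$. On the above event the exploration stays in $Q_3$, and it leaves a thin plus domain in which $G$ holds. Apply Lemma~\ref{lem:bulk} to the conditional law given each outcome of the exploration. The imbalances of these conditional laws average to at most the imbalance of the law of $X_T$.

Let $\pi'$ be the equilibrium on $W\setminus Q_3$ with $Q_3$ frozen minus. It is dominated by the equilibrium of each of the plus domains above. Therefore, up to an error $\ve(\rho)$, the law of $X_T$ is $c$ times a law that dominates $\pi'$, plus a measure of mass $1-c$.

Let $E$ be the decreasing event in (ii). On $E$ there is a minus path of diameter at least $r/3$ outside $Q_3$. Outside $Q_3$, the law $\pi'$ is the equilibrium of the plus domain $W$ conditioned on the boundary of $Q_3$ being minus. By (F4) and Proposition~\ref{prop:decay},
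\[
\pi'(E)\leq e^{C\delta_1\ell}L^Ce^{-cr}\leq e^{-c'L}
\]
for $\delta_1$ small. A chain started above $\pi'$ stays above $\pi'$, and any chain stays above the bottom chain. Hence $a_j:=\mathbb P(X_{jT}\in E)$ satisfies $a_{j+1}\leq(1-c)a_j+\pi'(E)+\ve(\rho)$. Taking $j=L$ proves (ii).

For (i), use the same argument with $Q_1,Q_2,Q_3$ empty and with one band that contains $W$ in its lowest $(1-\delta)n$ rows. Such a band may have slightly more than $\ell$ rows, which changes nothing in the proof of Lemma~\ref{lem:sweep}. Now $\pi'$ is the equilibrium of $W$, under which the event in (i) has probability $\ve(\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:even}]
Place $D$ in $W$, with $L$ a large multiple of $2+\operatorname{diam}D$. By Lemma~\ref{lem:erode}(i), from any initial state the event $G$ has probability $1-\ve(\rho)$ at all times after $L^K$. At some later polynomial time the law is balanced, and then Lemma~\ref{lem:bulk} shows that it is within $\ve(\rho)$ of equilibrium.
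\end{proof}

\subsection{There are no droplets}
On the torus a contractible cluster need not fit in any box, since its lift can be much longer than $L$. We therefore work with pieces of clusters.

An \emph{anchor} $Q$ is a run of at most $\delta_1\ell$ consecutive sites in a row or column, together with a lift $\hat Q$. Given $\s$, consider the lift to the plane of the minus vertices outside $Q$. A \emph{lobe} at $Q$ is a finite component of this set that has diameter at least $r$ and is adjacent to no lift of $Q$ other than $\hat Q$.

\begin{lem}[Existence of a bounded lobe]\label{lem:lobe}
There is $C_*$ such that, if $\s$ has a contractible minus cluster of diameter at least $7r$, then it has a lobe at some anchor $Q$ that lies within distance $C_*L$ of $\hat Q$.
\end{lem}
\begin{proof}
Let $J$ be a lift of the cluster, and let $H$ be $J$ with its holes filled. The sets $H$ of different lifts are disjoint and non-adjacent, so $H$ contains at most $L^2$ sites. Consider pairs $(\hat Q,F)$, where $\hat Q\subset H$ is an anchor and $F$ is a component of $H\setminus\hat Q$ of diameter at least $3r$. Such pairs exist, with $\hat Q$ a single site. Choose one with $|F|$ minimal.

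Suppose that some $z\in F$ is at distance more than $C_*L$ from $\hat Q$, say vertically. One of the rows in the middle third between them contains at most $4L/C_*\leq\delta_1\ell$ sites of $H$. Since $H$ has no holes, a single run $Q'$ of that row separates $z$ from $\hat Q$ in $H$. The component of $z$ in $H\setminus Q'$ is a proper subset of $F$ of diameter at least $3r$. This contradicts minimality.

Now let $z\in F$ be farthest from $\hat Q$. It has a neighbor outside $H$, so $z\in J$. Its component in $J\setminus\hat Q$ either reaches $\hat Q$ or is all of $J$, so it has diameter at least $r$. This component is the required lobe.
\end{proof}

\begin{prop}[No droplets]\label{prop:drop}
On the torus, for $\rho=A\log L$ with $A$ large and for balanced $\nu$, we have $\nu(\mathsf{Drop}(\rho))\leq\ve(\rho)$.
\end{prop}
\begin{proof}
By (F2) it suffices to treat minus clusters.

\medskip\noindent{\bf Step 1: objects that fit in a square.}
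Fix a translate of $W$. Explore its boundary, and run the dynamics only on the unrevealed vertices of $W$, for time $L^K$. By (F3) and Lemma~\ref{lem:bal}(ii), this changes $\nu$ by at most $\ve(\rho)$. Lemma~\ref{lem:erode}(i) and a union bound over the translates now give
\[
\nu(\text{some minus cluster has diameter in }[\rho,7r])\leq\ve(\rho).
\]
Next center $W$ at an anchor $Q$. Freeze $Q$, and explore the boundary of $W$ using only paths that avoid $Q$. In the same way, Lemma~\ref{lem:erode}(ii) gives
\begin{equation}\label{eq:inW}
\nu(\text{some lobe at $Q$ lies in the interior of }W)\leq\ve(\rho).
\end{equation}
Call a lobe \emph{short} if its diameter is at most $3r$. A short lobe either touches $\hat Q$, and then lies inside $W$, or is a cluster of $\s$. So short lobes have probability $\ve(\rho)$.

\medskip\noindent{\bf Step 2: lowering one side of a rectangle.}
Fix $Q$ and a rectangle $R\supset\hat Q$ of the plane, of diameter at most $3C_*L$. Let $\Omega_R$ be the set of pairs $(\s,J)$ with $J\subset R$ a lobe of $\s$ at $Q$. Give each pair the mass $\nu(\s)$, and write $\nu(\Omega_R)$ for the total mass. Let $n=\ell/10$, and suppose that the top side of $R$ is at distance more than $n+2$ from $\hat Q$. Let $R'$ be $R$ with its top side lowered by $n/2$. We claim that
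\begin{equation}\label{eq:cut}
\nu(\Omega_R)\leq C\,\nu(\Omega_{R'})+\ve(\rho).
\end{equation}

Let $S$ be the band of the torus formed by the top $n$ rows of $R$, and let $\hat S$ be the corresponding strip of the plane. Explore the row just above $S$, using only paths in that row and in $S$. Let $D$ be the unrevealed part of $S$. All neighbors of $D$ are plus, except possibly those in the row below $S$.

For every $(\s,J)\in\Omega_R$, the set $J\cap\hat S$ projects into $D$. Otherwise a minus path in $\hat S$ would lead from $J$ to the row above $R$. This path would either meet a lift of $Q$ other than $\hat Q$, or stay in $J$ and leave $R$. Both are impossible.

Define a chain on $\Omega_R$ as follows. For $x\in D$, jump from $(\s,J)$ to $(\s^x,J')\in\Omega_R$ at rate $c(\s,\s^x)$, for every $J'$ such that $J'\subset J$ if $x$ becomes plus, and $J'\supset J$ if $x$ becomes minus. Each transition comes with its reversal, and each $\s$ has at most $CL^2$ lobes in $R$. As in Lemma~\ref{lem:bal}(ii), running this chain for a time $t$ changes the masses by at most $CL^2t\,\cI(\nu)$.

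In this chain a vertex of $D$ becomes minus at most at the Glauber rate, because $J'$ is then unique. While $J$ is not short, a vertex of $D$ becomes plus at least at the Glauber rate. Indeed, removing a vertex from $J$ leaves a piece of diameter at least $r$. So, until $J$ becomes short, the coloring of $D$ dominates the bottom chain of the band $S$ with a plus wall above and a minus wall below.

Run the chain for time $T=L^{K_*}$, where $K_*$ is given by Lemma~\ref{lem:sweep} with $\delta=1/3$. With probability at least $c$, in the dominated chain all minus paths that meet the top $n/2$ rows have logarithmic diameter. On this event, either $J$ has been short at some time, or $J\subset R'$ at time $T$.

The total jump rate is at most $CL^2$, so each visit to a state lasts for a time $L^{-2}$ with probability at least $c$. By near-invariance and Step 1, the mass of the trajectories that visit a short lobe before time $T$ is therefore at most $L^CT\ve(\rho)$. Since $T$ does not depend on $A$, this is $\ve(\rho)$. This proves \eqref{eq:cut}.

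\medskip\noindent{\bf Step 3: conclusion.}
Start from the rectangle of all points within distance $C_*L$ of $\hat Q$, and apply \eqref{eq:cut} to its four sides. After a bounded number of steps the rectangle lies in the interior of $W$, and \eqref{eq:inW} applies. A union bound over the anchors and Lemma~\ref{lem:lobe} complete the proof.
\end{proof}

\subsection{There are no stripes}
Let $G^+$ and $G^-$ be the sets $[\eta]$ for the all-plus and the all-minus coloring. Thus $G^+$ is the event $G$ of Lemma~\ref{lem:bulk} with $\rho=\rho_2$.

\begin{prop}[No stripes]\label{prop:stripe}
For every $k$ the scales can be chosen so that $\nu(G^+\cup G^-)\geq1-L^{-k}$ for balanced $\nu$ on the torus.
\end{prop}
\begin{proof}
Choose $A_0$ so that the bound in Proposition~\ref{prop:move} is at most $L^{-k-10}$. By Lemma~\ref{lem:pinch} and Proposition~\ref{prop:drop}, we can then choose $A_1$ so that $\nu(\text{pinched somewhere})\leq L^{-k-10}$. Finally take $A_2$ large, so that also $\nu(\mathsf{Drop}(\rho_2))\leq L^{-k-10}$. It remains to bound $\sum\nu[\eta]$ over the striped $\eta$ that have a contour.

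Such an $\eta$ has at least two contours, all with the same direction. Pick one of them, $\g$, and pick $v$ not parallel to this direction. Translate $\g$ by $v$ repeatedly, for as long as the pair is movable. This stops within $L$ steps, since a translation by a full period would carry $\g$ across another contour. The final coloring is pinched, and so is every element of its class.

A given pair $(\eta',\g')$ occurs along at most $2L$ of these sequences, and a coloring has at most $CL^2$ contours. Summing the increments along all sequences and using Proposition~\ref{prop:move}, we obtain
\[
\sum\nu[\eta]\leq CL^3\bigl(\nu(\text{pinched somewhere})+L^{-k-10}\bigr)\leq L^{-k-1}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $\epsilon=L^{-k-1}$. Let $\pi^+$ be the law given by Lemma~\ref{lem:bulk} on the torus with $\rho=\rho_2$, and let $\pi^-$ be its image under a unit translation and the exchange of colors. By Proposition~\ref{prop:stripe} and Lemma~\ref{lem:bulk}, every balanced law is within $O(\epsilon)$ of a mixture of $\pi^+$ and $\pi^-$. In particular, by symmetry, $\mu$ is within $O(\epsilon)$ of $\frac12(\pi^++\pi^-)$.

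By its construction, $\pi^+$ has dependence range $O(\log L)$ and dominates $\mu^+_\infty$ locally. Phase coexistence gives $\pi^+(M)\geq cL^2$, and Hoeffding's inequality shows that $\pi^+(M\leq2)$ is superpolynomially small. Hence $\mu^\ee$ and $\mu^\oo$ are within $O(\epsilon)$ of $\pi^+$ and $\pi^-$. Since $k$ is arbitrary, $\mu(|M|\leq2)$ is superpolynomially small, and so are $\cI(\mu^\ee)$ and $\cI(\mu^\oo)$.

By Lemma~\ref{lem:bal}(i), from any $\s$ the law is balanced at some time before $T=L^C$. By Lemma~\ref{lem:bal}(ii), mixtures of $\mu^\ee$ and $\mu^\oo$ hardly change up to time $T$. Using the Markov property at time $t-T$, we conclude that for all $t\geq T$ there is $u_t(\s)\in[-1,1]$ with
\begin{equation}\label{eq:mix}
\Bigl\|P_t(\s,\cdot)-\frac{1+u_t(\s)}2\,\mu^\ee-\frac{1-u_t(\s)}2\,\mu^\oo\Bigr\|=O(\epsilon).
\end{equation}
From now on we discard the centers. The empty configuration is invariant under the symmetry that exchanges the two phases. For it we have $u_t=O(\epsilon)$, which proves (iii).

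Let $\mathsf E$ be the conditional expectation under $\mu$ given whether $M>0$. It has rank two. By \eqref{eq:mix}, the operator $P_T(I-\mathsf E)$ has norm $O(\epsilon)$ on $L^\infty(\mu)$, and it has norm at most $2$ on $L^1(\mu)$. By the Riesz--Thorin theorem its norm on $L^2(\mu)$ is $O(\sqrt\epsilon)$. Hence $e^{-\kappa_2T}\leq1/e$, that is, $\kappa_2\geq1/T$.

Let $G'$ be the event that all minus clusters have diameter less than $L/20$. It contains $G^+$ and is disjoint from $G^-$, so $\mu(G')\to1/2$. A transition that leaves $G'$ creates a cluster of diameter between $L/20$ and $L/5$. By Corollary~\ref{cor:torus}(i), the Dirichlet form of $\mathbf 1_{G'}$ is at most $e^{-cL}$. The centers relax independently at rate one, so this gives $\kappa_1\leq e^{-cL}$ and proves (i).

Finally, normalize $f$ so that $\max|f|=1$ and $\alpha:=\frac12(\mu^\ee(f)-\mu^\oo(f))\geq0$. Since $\mu(f)=0$, integrating $f$ in \eqref{eq:mix} gives $e^{-\kappa_1t}f(\s)=\alpha u_t(\s)+O(\epsilon)$. Take $t=T$ and $|f(\s)|=1$ to get $\alpha=1-O(\epsilon)$. Therefore $u_t=e^{-\kappa_1t}f+O(\epsilon)$. The chain started from $\ee$ dominates the one started from $\mu^\ee$, so $u_T(\ee)=1-O(\epsilon)$. This proves (ii). \qed

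\section{Proof of auxiliary results}\label{sec:proofs}
\subsection{Results on crossings}\label{sec:cross}
We use the following duality. Take a square of sites with an even side, with plus frozen on its left and right and minus frozen above and below. Exactly one of a horizontal plus crossing and a vertical minus crossing occurs. The quarter turn about the center reverses parity, so by (F2) each has probability $1/2$.

\begin{proof}[Proof of Lemma~\ref{lem:push}]
We may assume that $n$ is even. The reflection in the middle line of the band is then a symmetry that exchanges the colors. Let $\mathcal M$ consist of the $h$ middle rows, with $h\approx n/2$ even. A \emph{crossing} is a path of $\mathcal M$ from its bottom row to its top row that meets these rows only at its ends.

It suffices to show that, with probability at least $c^{m/n}$, there is no minus crossing. Indeed, we can then explore upwards from the bottom row of $\mathcal M$. On this event the exploration does not reach the minus wall, and the rest dominates a Dobrushin band of height about $3n/4$. A bounded number of repetitions proves the lemma.

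Let $u\approx h/100$ be even, and let $I_x$ be the segment $[x,x+u]$ of the bottom row of $\mathcal M$. If a minus crossing ends directly above $I_0$ with probability at most $1/2$, then the FKG inequality over translates gives the claim. Otherwise, by reflection, a plus crossing starts in $I_0$ with probability at least $1/2$. We show that then the event $E$ that no minus crossing starts in $I_u$ has probability at least $c$. The FKG inequality again gives the claim.

An \emph{arm} is a plus path of $\mathcal M$ that meets the bottom row only at its start. By left-right symmetry, one of the following two events has probability at least $1/6$:
\begin{itemize}
\item[(a)] some plus crossing from $I_0$ stays in the columns $[-20u,21u]$;
\item[(b)] some arm from $I_0$ reaches the column $21u$ within the columns $[-20u,21u]$.
\end{itemize}

\noindent{\bf Case (a).}
With probability at least $1/36$ there are plus crossings in both $[-41u,0]$ and $[3u,44u]$. Take an $h\times h$ square of $\mathcal M$ that contains these columns, and explore its left and right sides within the square. If both crossings exist, the exploration does not reach $I_u$. Whenever this is so, a minus crossing from $I_u$ must cross the square vertically through unrevealed vertices. By monotonicity and duality this has conditional probability at most $1/2$. Hence $\mathbb P(E)\geq1/72$.

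\medskip\noindent{\bf Case (b).}
Suppose first that, with probability at least $1/100$, some arm from $I_{2u}$ reaches the column $21u$ without going left of $-10u$. Translate and reflect this event, and use the FKG inequality. With probability at least $10^{-4}$, within the columns $[-16u,19u]$, there are an arm from $I_0$ to the right side and an arm from $I_{2u}$ to the left side. These arms meet, so $E$ holds.

Otherwise, work in the columns $[-20u,21u]$. With probability at least $1/36-1/100$ there are arms from both $I_0$ and $I_{2u}$ to the column $21u$, and every such arm from $I_{2u}$ goes left of $-10u$. Let $\g$ be the outermost of these arms from $I_0$, and $\g'$ the innermost from $I_{2u}$, as seen from the bottom right corner. If they meet, $E$ holds. If not, they bound a Jordan domain $D$, together with two \emph{caps}, one in the bottom row and one in the column $21u$. Condition on $\g$, $\g'$ and all colors outside $D$. A minus crossing from $I_u$ contains a path in $\bar D$ from cap to cap. We show that such a minus path has conditional probability at most $1/2$.

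Let $\theta$ be the reflection in the vertical axis $x=-5u+1/2$. It reverses parity, and the caps are disjoint from $\theta\bar D$. We claim that
\begin{equation}\label{eq:meet}
p\cap\theta p'\neq\emptyset\quad\text{for any two cap-to-cap paths $p,p'$ in $\bar D\setminus(\g\cup\g')$}.
\end{equation}
Since $\g'$ goes left of the axis, so does every cap-to-cap path. Hence some segment of the axis in $D$ joins $\g$ to $\g'$. The component $O$ of $D\cap\theta D$ that contains this segment is a symmetric Jordan domain. Its boundary meets the axis only at the two ends of the segment.

Choose continuous functions $\phi,\phi'$ on $\bar D$ that are positive on $\g$, negative on $\g'$, and vanish only on $p$ and $p'$, respectively. Each point of $\partial O$ lies on one of $\g,\g',\theta\g,\theta\g'$. So, on $\partial O$, the maps $(\phi,\phi'\circ\theta)$ and $(\phi,\phi\circ\theta)$ are linearly homotopic in $\mathbb R^2\setminus\{0\}$. Composing the second map with $\theta$ exchanges its coordinates, and at the ends of the segment it takes values on opposite halves of the diagonal. Its argument therefore changes by the same odd multiple of $\pi$ along each half of $\partial O$. The winding number is odd, so the first map has a zero in $O$. This proves \eqref{eq:meet}.

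Let $U$ be the set of vertices in $D\cap\theta D$. Every neighboring site of $U$ outside $U$ lies on $\g\cup\g'$ or on its mirror image. Freeze it plus if it lies only on the former, and minus if it lies only on the latter. If it lies on both, freeze it plus on the left of the axis and minus on the right. The resulting law on $U$ is dominated by the true conditional law. It is invariant under $\theta$ combined with the exchange of colors.

Let $E'$ be the event that $\bar D\setminus(\g\cup\g')$ contains no minus cap-to-cap path, even when all vertices outside $U$ are counted as minus. By \eqref{eq:meet}, $E'$ and its image under the symmetry cannot both fail. So $E'$ has probability at least $1/2$, and $\mathbb P(E)\geq c$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
For even $j$, let $g(j)$ be the $\mu^+_\infty$-probability that a minus path joins $0$ to $(j,0)$. By the FKG inequality, $g(j)\leq e^{-\tau j}$, where $\tau:=\lim-j^{-1}\log g(j)$. Reflecting in a row or column through $y$ and using the FKG inequality again, we see that $x$ and $y$ are joined with probability at most $Ce^{-\tau|x-y|}$. Every finite plus domain dominates $\mu_\infty^+$, so it suffices to prove $\tau>0$. Suppose that $\tau=0$.

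Let $p(n)$ be the probability of a minus loop in a cylinder with $n$ rows, circumference $m\geq20n$, and two plus walls. We first show that
\begin{equation}\label{eq:narrow}
p(n)\geq c^{m/n}p(2n).
\end{equation}
In the cylinder with $2n$ rows, reveal the plus cluster of the lower wall. If there is a minus loop, the remaining region has a minus lower boundary. By Lemma~\ref{lem:push} with colors exchanged, there is then a minus loop in the top $n/4$ rows with conditional probability at least $c^{m/n}$. Given these rows, Lemma~\ref{lem:push} shows that, with probability at least $c^{m/n}$, no minus path crosses the next $n/4$ rows. Conversely, condition on this last event and explore upwards from the lowest of those rows. The remaining region is a plus domain with at most $n$ rows, so it contains a minus loop with probability at most $p(n)$. This gives \eqref{eq:narrow}.

Fix a large even $n$. Since $\tau=0$, there are $j$ and a finite plus box in which $0$ is joined to $(j,0)$ with probability at least $e^{-j/n}$. Take $N=2^in$ larger than this box, and let $m$ be a large multiple of $j$ and $9n$. Monotonicity and the FKG inequality give $p(N)\geq e^{-m/n}$. Iterating \eqref{eq:narrow}, we get $p(n)\geq e^{-Cm/n}$, with $C$ independent of $n$.

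Divide the cylinder with $n$ rows periodically into one $7n\times n$ block followed by two squares. With probability at least $e^{-Cm/n}$ all blocks have horizontal minus crossings. By duality, given everything else, each square has a vertical plus crossing with probability at least $1/2$. When all these crossings exist, exploring the line between the two squares of each pair separates the blocks. Each block is then in its own plus domain, contained in a $9n\times n$ rectangle. Let $q$ be the probability that, in this rectangle with plus boundary, a minus path crosses the middle block horizontally. Then
\[
e^{-Cm/n}\,4^{-m/9n}\leq q^{m/9n},
\]
so $q\geq c$ uniformly in $n$.

Four such crossings form a minus circuit in an annulus. By the FKG inequality it has probability at least $c^4$, even with plus on both boundaries of the annulus. Using disjoint annuli, we find that $\mu_\infty^+$-almost surely every finite set is surrounded by a minus circuit. Conditioning on outermost circuits gives $\mu^+_\infty\preceq\mu_\infty^-$, which contradicts phase coexistence.
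\end{proof}

\subsection{Results on balanced laws}\label{sec:bal}
\begin{proof}[Proof of Lemma~\ref{lem:bal}]
The relative entropy of $\nu$ with respect to $\mu$ is at most $CL^2$. It decreases at rate $\frac12\sum(p-q)\log(p/q)$, where $p$ and $q$ run over the two terms in the definition of $\cI$. We have $(p-q)^2\leq\frac12(p+q)(p-q)\log(p/q)$ and $\sum(p+q)\leq CL^2$. The Cauchy--Schwarz inequality gives (i).

If $\mathcal L'$ is the generator of $P_t'$, then $\|\nu\mathcal L'\|_1\leq\cI(\nu)$, which gives (ii).

The dynamics in any subset of a box of side $w$ has mixing time at most $e^{Cw}$, for all boundary conditions. This is the usual canonical-path bound \cite{BKMP}: pass from one coloring to another in lexicographic order, keeping the $O(w)$ sites of the front empty. Applying (ii) to the dynamics in $B$ for time $Le^{Cw}$ gives (iii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bulk}]
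In this proof, \emph{small} means at most $\ve(\rho)+L^K\cI(\nu)$. Put $\nu_G:=\nu(\,\cdot\cap G)$. By Corollary~\ref{cor:torus}(i) and Lemma~\ref{lem:bal}(iii), the $\nu$-probability that some minus cluster has diameter in $[\rho,50\rho]$ is small.

Let $B$ be a rectangle of side at most $40\rho$. If resampling $B$ leads from $G$ to its complement, it creates such a cluster. Since $\nu_G\Pi_B\leq\nu\Pi_B$, and $\nu\Pi_B$ is close to $\nu$, the mass $\nu_G\Pi_B(G^c)$ is small. So $\nu_G\Pi_B\leq\nu_G$ up to a measure of small mass. The two measures have the same total mass, so $\|\nu_G\Pi_B-\nu_G\|$ is small. The same then holds for a sequence of $L^2$ such updates, and the mass of the sequences that ever leave $G$ is small.

Couple these updates monotonically with the same updates started from all plus. In each update, first reveal the minus clusters of the lower copy that are attached to boundary vertices where the two copies differ. The rest of the rectangle then has the same boundary colors in both copies, and we let the copies agree there. So, while the lower copy is in $G$, new disagreements lie within distance $\rho+1$ of a disagreement on the boundary of the rectangle.

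Take a grid with spacings in $[20\rho,40\rho]$. In the first round, update the interiors of its tiles. This leaves disagreements only within distance $\rho+1$ of the grid. In the second round, update a rectangle of half-width $2\rho$ along each grid edge, ending at distance $3\rho$ from the corners. This leaves disagreements only within distance $4\rho+2$ of the corners. In the third round, update the boxes of radius $5\rho$ around the corners. Now the copies agree, which proves the estimate.

In a thin domain, apply the estimate to $\nu=\mu$ and use Corollary~\ref{cor:torus}(ii).
\end{proof}

\subsection{Results on contours}\label{sec:move}
\begin{proof}[Proof of Lemma~\ref{lem:pinch}]
Let $B$ be the box of radius $\rho_0$ around $z$, and suppose that $\s$ is pinched at $z$. Then four paths of alternating colors lead from the neighbors of $B$ to distance $\rho_1-1$, outside $B$. Let $\s^+$ and $\s^-$ be obtained by recoloring the boundary circuit of $B$ plus and minus, as in (F4). We claim that one of them lies in $\mathsf{Drop}(\rho_1/2)$.

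Suppose not, and pass to the plane, with $\hat B$ a lift of $B$. The outer part of each minus path belongs to an infinite cluster of $\s^+$. Hence the path is joined to the lift of a minus loop, by vertices that are minus in $\s$ and avoid all lifts of $B$. The same holds for the plus paths, using $\s^-$.

Loops of opposite colors are disjoint, so the four lifted loops are parallel. Two of them with opposite colors cannot lie on the same side of $\hat B$, because the nearer one would block the connection to the other. Hence both minus lines lie on the same side, and the two minus paths are joined outside $\hat B$. In $\s^-$ this connection closes to a minus circuit around one of the plus paths. So that path belongs to a finite cluster of $\s^-$, a contradiction.

Let $B'$ be the $3$-neighborhood of $B$. The maps $\s\mapsto\s^\pm$ are at most $e^{C\rho_0}$-to-one, and they change the $\nu\Pi_{B'}$-probability by a factor at most $e^{C\rho_0}$. Lemma~\ref{lem:bal}(iii) completes the proof.
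\end{proof}

To translate contours we need a local formula for the weights $\mu[\eta]$. For an admissible $\eta$ and a set $P$ that contains its pins, define $[\eta]_P$ like $[\eta]$, but requiring agreement on all of $P$. A \emph{cell} is the set of vertices in a translate of $[0,2)^2$ by $2\Z^2$.

\begin{lem}[Weights are quasi-local]\label{lem:weights}
There are uniformly bounded functions $\Psi_x$, covariant under the symmetries in (F2), such that
\[
\log\mu[\eta]_P=\mathrm{const}+\sum_x\Psi_x(\eta,P)\pm\ve(\rho_2).
\]
Changing $(\eta,P)$ only at distance at least $s$ from $x$ changes $\Psi_x$ by at most $Ce^{-cs}$. There is a constant $\psi$ such that the sum of $\Psi_x$ over a cell at distance $s$ from $P$ is $\psi+O(e^{-cs})$, whatever the color of the cell.
\end{lem}
\begin{proof}
Freezing $P$ to the colors of $\eta$ splits the torus into plus domains and minus domains. Let $q_x(\eta,P)$ be the probability that $\s_x=\eta_x$ when $P$, and all vertices at distance at least $L/4$ from $x$, are frozen to $\eta$. By monotonicity, $q_x\geq c$. By Proposition~\ref{prop:decay} and the coupling used for Lemma~\ref{lem:bulk}, changing the data at distance at least $s$ changes $q_x$ by at most $Ce^{-cs}$.

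We also have $\mu(\s_x=\eta_x\mid[\eta]_P)=q_x(\eta,P)\pm\ve(\rho_2)$. To see this, condition on the colors outside the box of radius $3\rho_2$ around $x$, and on the components of $\{\s\neq\eta\}$ that meet this outside. These components stay at distance more than $\rho_2$ from $x$. What remains consists of planar plus and minus domains, conditioned on an event of probability $1-\ve(\rho_2)$.

Order the vertices uniformly at random, and let $S_x$ be the set of vertices that precede $x$. For every order,
\[
\mu(\eta)=\mu[\eta]_P\prod_x\mu\bigl(\s_x=\eta_x\mid[\eta]_{P\cup S_x}\bigr).
\]
Define $\Psi_x$ as half the sum of the logarithms of the weights \eqref{eq:weights} of the edges at $x$, minus $\mathbb E\log q_x(\eta,P\cup S_x)$. Taking logarithms and averaging over the order gives the formula. For $P=\emptyset$, the cell sums of the all-plus and all-minus colorings are equal by (F2), and we call their value $\psi$.
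\end{proof}

We write $\Psi_x(\eta)$ when $P$ is the set of pins of $\eta$.

\begin{lem}[Local changes]\label{lem:local}
Let $\eta,\eta'$ be admissible and agree outside a box $B$ of side at most $\rho_2$. Suppose that the concentric box $B'$ of radius $5\rho_2$ is free, and let $\tilde\nu=\nu\Pi_{B'}$. Then
\[
\frac{\tilde\nu[\eta]}{\mu[\eta]}=(1\pm\ve(\rho_2))\,\frac{\tilde\nu[\eta']}{\mu[\eta']}.
\]
\end{lem}
\begin{proof}
Partition $[\eta]$ according to the union $\zeta$ of the components of $\{\s\neq\eta\}$ that meet the complement of $B'$. This set is at distance at least $3\rho_2$ from $B$, so the same sets $\zeta$ occur for $\eta'$. The density $d\tilde\nu/d\mu$ depends only on the colors outside $B'$, so it takes the same constant value on corresponding parts.

Each part has the form $[\eta^\zeta]_P$. Here $\eta^\zeta$ is $\eta$ with the colors on $\zeta$ reversed, and $P$ consists of the pins of $\eta$, the complement of $B'$, $\zeta$ and its neighbors. Apply Lemma~\ref{lem:weights} to the ratio of the weights of corresponding parts. The terms with $x$ farther than $\rho_2$ from $B$ cancel up to $\ve(\rho_2)$. The other terms are within $\ve(\rho_2)$ of those for $[\eta]$ and $[\eta']$. So this ratio is $(1\pm\ve(\rho_2))\,\mu[\eta]/\mu[\eta']$ for every $\zeta$. Summing over $\zeta$ proves the lemma.
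\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:move}]
Below, $C_1$ denotes constants that depend on $A_0$ and $A_1$ but not on $A_2$. Tile the torus by rectangular \emph{blocks} that are unions of cells and have sides in $[u,2u]$, where $u=\rho_0/20$. Fix a movable pair $(\eta,\g)$, and let $\eta^v$ be the translate of the whole coloring by $v$.

\medskip\noindent{\bf Step 1: a path from $\eta$ to $\eta^\g$.}
Let $\mathcal B$ be the set of blocks within distance $u$ of $\g$. To each of them assign a point of $\g$ within distance $u$. Order the blocks by the positions $z_1,z_2,\dots,z_N$ of these points along $\g$, and let $R_j$ be the union of the first $j$ blocks. The \emph{seam} $S_j$ is the part of the boundary of $R_j$ that touches another block of $\mathcal B$. The rest of this boundary is at distance at least $u$ from all contours.

Suppose that the blocks $i\leq j<i'$ touch. Then $z_i$ and $z_{i'}$ are within distance $\rho_0$. Since there is no pinch, one of the two arcs of $\g$ between them stays within distance $\rho_1$ of $z_i$. This arc contains $z_j$ or $z_1$. Hence $S_j$ lies within distance $2\rho_1$ of $\{z_1,z_j\}$, and its length is at most $C_1\log L$.

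Let $\eta_j$ be equal to $\eta^v$ on $R_j$ and to $\eta$ elsewhere. If this creates forbidden edges, they lie on the seam, and we remove them by coloring their even endpoints minus. Then $\eta_0=\eta$ and $\eta_N=\eta^\g$. Consecutive colorings differ only in a box of side at most $3u$.

\medskip\noindent{\bf Step 2: the weights along the path.}
Let $d_x$ be the distance from $x$ to $S_j$. For $x\in R_j$, the colorings $\eta_j$ and $\eta^v$, and their pins, agree within distance $\min(d_x,u/2)-C$ of $x$. For $x\notin R_j$ the same holds for $\eta_j$ and $\eta$. By Lemma~\ref{lem:weights} and covariance,
\[
\log\frac{\mu[\eta_j]}{\mu[\eta]}=\sum_{x\in R_j-v}\Psi_x(\eta)-\sum_{x\in R_j}\Psi_x(\eta)+O(|S_j|)\pm\ve(\rho_0).
\]
The sets $(R_j-v)\setminus R_j$ and $R_j\setminus(R_j-v)$ consist of equally many cells, all along the boundary of $R_j$. All but $O(|S_j|)$ of these cells are at distance at least $u/2$ from the pins, so each contributes $\psi\pm\ve(\rho_0)$. The difference of the two sums is therefore $O(|S_j|)\pm\ve(\rho_0)$. Since $S_N$ is empty, we obtain, for $A_0$ large,
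\begin{equation}\label{eq:ratio}
\mu[\eta]\leq L^{C_1}\mu[\eta_j]\quad\text{for all }j,\qquad\mu[\eta^\g]=(1\pm\ve(\rho_0))\,\mu[\eta].
\end{equation}
For small $A_0$ the proposition is trivial.

\medskip\noindent{\bf Step 3: congestion.}
We claim that each $\s$ lies in $[\eta_j]$ for at most $L^{C_1}$ triples $(\eta,\g,j)$. Record $j$, $z_1$ and $z_j$. Record which blocks within distance $3\rho_1$ of these points belong to $R_j$ and which belong to $\mathcal B$; this determines $S_j$. Finally, record the colors of $\eta$ and $\eta_j$ within distance $10$ of $S_j$. There are at most $L^{C_1}$ possible records.

The contours of $\eta_j$ are contours of $\s$. They are the noncontractible ones and those that the record displays near $S_j$. So $\s$ and the record determine $\eta_j$.

Away from the seam these contours do not meet the boundary of $R_j$. Hence each arc between two visits to the $3$-neighborhood of the seam lies entirely inside or entirely outside $R_j$, and the record tells which. A closed contour that avoids this neighborhood lies in $R_j$ exactly when it meets a recorded block of $R_j$. Translating the inside parts by $-v$ recovers the contours of $\eta$ away from the seam, and the record supplies the rest. Finally, $\g$ is the contour through $z_1$. This proves the claim.

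\medskip\noindent{\bf Step 4: summation.}
Put $g(\eta):=\nu[\eta]/\mu[\eta]$. Let $\tilde\nu_j$ be the law of Lemma~\ref{lem:local} for the step from $\eta_j$ to $\eta_{j+1}$. By that lemma and \eqref{eq:ratio},
\[
\mu[\eta]\,|g(\eta_j)-g(\eta_{j+1})|\leq L^{C_1}\Bigl(|\nu-\tilde\nu_j|\,[\eta_j]+|\nu-\tilde\nu_j|\,[\eta_{j+1}]+\ve(\rho_2)\,\tilde\nu_j[\eta_j]\Bigr).
\]
Sum over $(\eta,\g,j)$, grouping the terms by the box $B'$. By Step 3 and Lemma~\ref{lem:bal}(iii),
\[
\sum_{(\eta,\g)}\mu[\eta]\,|g(\eta)-g(\eta^\g)|\leq L^{C_1}\bigl(\ve(\rho_2)+L^K\cI(\nu)\bigr).
\]
This is at most $\ve(\rho_0)$ if we first take $A_2$ large and then take $\cI(\nu)$ small. Moreover, by \eqref{eq:ratio},
\[
|\nu[\eta]-\nu[\eta^\g]|\leq\mu[\eta]\,|g(\eta)-g(\eta^\g)|+\ve(\rho_0)\,\nu[\eta^\g].
\]
The sets $[\eta^\g]$ of distinct striped colorings are disjoint, and each such coloring arises from at most $CL^2$ pairs. Summing completes the proof.
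\end{proof}

\section{Conclusions and future work}\label{sec:future}
The absence of deep wells, known from \cite{NZB} for a fixed grid and $\beta\to\infty$, holds at every fixed activity with phase coexistence, and in a strong form: everything except the tunneling between the two phases happens in polynomial time.

Several questions are not answered here. Our exponents depend on the activity and are far from optimal. We expect $\kappa_2$ to be of order $L^{-3}$, the rate at which two parallel interfaces diffuse into each other. We do not determine the sharp asymptotics of $\kappa_1$, nor the critical configurations at fixed activity. We do not treat critical activities, and we do not show that the coexistence region is a half-line.

The proof is also two-dimensional in an essential way. In higher dimensions the seam used to translate an interface is no longer of logarithmic size, and rigid interfaces should create additional wells. On the triangular lattice there are three phases and no monotonicity, but the translation of contours does not rely on a comparison of dynamics and may still be useful there.

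\begin{thebibliography}{99}\small
\bibitem{BJZ} S.~Baldassarri, V.~Jacquier, A.~Zocca. Critical configurations of the hard-core model on square grid graphs. arXiv:2308.05041 (2023).
\bibitem{BET} R.~J.~Baxter, I.~G.~Enting, S.~K.~Tsang. Hard-square lattice gas. \emph{J. Stat. Phys.} 22 (1980).
\bibitem{vdBM} J.~van den Berg, C.~Maes. Disagreement percolation in the study of Markov fields. \emph{Ann. Probab.} 22 (1994).
\bibitem{BKMP} N.~Berger, C.~Kenyon, E.~Mossel, Y.~Peres. Glauber dynamics on trees and hyperbolic graphs. \emph{Probab. Theory Related Fields} 131 (2005).
\bibitem{BCGRT} A.~Blanca, Y.~Chen, D.~Galvin, D.~Randall, P.~Tetali. Phase coexistence for the hard-core model on $\Z^2$. \emph{Combin. Probab. Comput.} 28 (2019).
\bibitem{BGRT} A.~Blanca, D.~Galvin, D.~Randall, P.~Tetali. Phase coexistence and slow mixing for the hard-core model on $\Z^2$. arXiv:1211.6182 (2012).
\bibitem{Borgs} C.~Borgs, J.~Chayes, A.~Frieze, J.~H.~Kim, P.~Tetali, E.~Vigoda, V.~Vu. Torpid mixing of some Monte Carlo Markov chain algorithms in statistical physics. \emph{FOCS} (1999).
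\bibitem{BdH} A.~Bovier, F.~den Hollander. \emph{Metastability: A Potential-Theoretic Approach}. Springer (2015).
\bibitem{Dob} R.~L.~Dobrushin. The problem of uniqueness of a Gibbsian random field and the problem of phase transitions. \emph{Funct. Anal. Appl.} 2 (1968).
\bibitem{DGPS} H.~Duminil-Copin, A.~Glazman, R.~Peled, Y.~Spinka. Macroscopic loops in the loop $O(n)$ model at Nienhuis' critical point. \emph{J. Eur. Math. Soc.} 23 (2021).
\bibitem{DCT} H.~Duminil-Copin, V.~Tassion. Renormalization of crossing probabilities in the planar random-cluster model. arXiv:1901.08294 (2019).
\bibitem{GK} D.~Gamarnik, D.~Katz. Sequential cavity method for computing free energy and surface pressure. \emph{J. Stat. Phys.} 137 (2009).
\bibitem{GG} S.~Ganguly, R.~Gheissari. Polynomial mixing for 2D Ising with plus boundary conditions. arXiv:2611.31180 (2026).
\bibitem{GHM} H.-O.~Georgii, O.~H\"aggstr\"om, C.~Maes. The random geometry of equilibrium phases. In \emph{Phase Transitions and Critical Phenomena} 18 (2001).
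\bibitem{GH} H.-O.~Georgii, Y.~Higuchi. Percolation and number of phases in the two-dimensional Ising model. \emph{J. Math. Phys.} 41 (2000).
\bibitem{GSi} R.~Gheissari, A.~Sinclair. Low-temperature Ising dynamics with random initializations. \emph{STOC} (2022).
\bibitem{GSl} R.~Gheissari, A.~Sly. Rapid phase ordering of Ising dynamics on $\Z^2$. arXiv:2605.08052 (2026).
\bibitem{Har} T.~E.~Harris. A correlation inequality for Markov processes in partially ordered state spaces. \emph{Ann. Probab.} 5 (1977).
\bibitem{HPR} T.~Helmuth, W.~Perkins, G.~Regts. Algorithmic Pirogov--Sinai theory. \emph{Probab. Theory Related Fields} 176 (2020).
\bibitem{Hol} R.~Holley. Free energy in a Markovian model of a lattice spin system. \emph{Comm. Math. Phys.} 23 (1971).
\bibitem{LMRRW} K.~Liu, S.~Mohanty, P.~Raghavendra, A.~Rajaraman, D.~X.~Wu. Locally stationary distributions: a framework for analyzing slow-mixing Markov chains. \emph{FOCS} (2024).
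\bibitem{LMST} E.~Lubetzky, F.~Martinelli, A.~Sly, F.~L.~Toninelli. Quasi-polynomial mixing of the 2D stochastic Ising model with ``plus'' boundary up to criticality. \emph{J. Eur. Math. Soc.} 15 (2013).
\bibitem{Mar} F.~Martinelli. On the two-dimensional dynamical Ising model in the phase coexistence region. \emph{J. Stat. Phys.} 76 (1994).
\bibitem{MT} F.~Martinelli, F.~L.~Toninelli. On the mixing time of the 2D stochastic Ising model with ``plus'' boundary conditions at low temperature. \emph{Comm. Math. Phys.} 296 (2010).
\bibitem{NZB} F.~R.~Nardi, A.~Zocca, S.~C.~Borst. Hitting time asymptotics for hard-core interactions on grids. \emph{J. Stat. Phys.} 162 (2016).
\bibitem{OV} E.~Olivieri, M.~E.~Vares. \emph{Large Deviations and Metastability}. Cambridge University Press (2005).
\bibitem{Ran} D.~Randall. Slow mixing of Glauber dynamics via topological obstructions. \emph{SODA} (2006).
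\end{thebibliography}
\end{document}
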